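\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}

\newcommand \CC {\mathbb C}
\newcommand \cP {\mathbb {CP}}
\newcommand \C {\mathcal C}
\newcommand \cO {\mathcal O}
\newcommand \cN {\mathcal N}
\newcommand \cH {\mathcal H}
\newcommand \si {\sigma}
\newcommand \eps {\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{On flattening points on the ovals of real algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a map of degree $d$ from an $M$-curve of any genus to
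$\cP^n$ has at most $(n+1)(d-n)$ flattening points on each oval, and
that a map attaining this bound is real in suitable projective
coordinates. The bound is sharp and is a special case of an inequality
valid for all real algebraic curves. In particular, an oval of a plane
$M$-curve of degree $d$ has at most $3d-6$ inflection points.
\end{abstract}

\maketitle

\section{Introduction}\label{sc:intro}

Let $\C$ be a compact Riemann surface of genus $g$ with canonical
bundle $K$, and let $\Psi=(e_0:\dots:e_n):\C\to\cP^n$, $n\ge1$, be a
holomorphic map whose image lies in no hyperplane. All maps to $\cP^n$
in this paper are of this kind. The coordinates $e_j$ are sections of
$L=\Psi^*\cO(1)$, and $d=\deg L$ is the {\em degree} of $\Psi$. The
{\em flattening points} of $\Psi$ are the zeros of the Wronskian
$$
W=\det\bigl(e_j^{(i)}\bigr)_{0\le i,j\le n},
$$
which is a section of $L^{n+1}\otimes K^{n(n+1)/2}$. They are the
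critical points if $\Psi$ is a meromorphic function, the inflection
points if $\Psi$ embeds $\C$ in the plane, and the Weierstrass points
if $\Psi$ is the canonical map. We write $w(A)$ for the number of
flattening points in a set $A\subset\C$, always counted with
multiplicities. Thus
\begin{equation}\label{eq:total}
w(\C)=(n+1)\bigl(d+n(g-1)\bigr).
\end{equation}

\medskip
\noindent{\bf Definition.} By a {\em real curve} $(\C,\si)$ we mean
$\C$ together with an antiholomorphic involution $\si$. The fixed
points of $\si$ are called {\em real}, and all connected components of
the fixed point set are called {\em ovals}. There are at most $g+1$
ovals, and a curve with exactly $g+1$ is an {\em $M$-curve}. A map
$\Psi$ is {\em projectively real} if in suitable coordinates on $\cP^n$
it takes $\si$ to complex conjugation.

\medskip
For $g=0$ the following statement, conjectured by B.~and M.~Shapiro,
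was proved by A.~Eremenko and A.~Gabrielov \cite{EG} for $n=1$ and by
E.~Mukhin, V.~Tarasov, and A.~Varchenko \cite{MTV} for all $n$.

\begin{theorem}[\cite{EG,MTV}]\label{th:MTV}
A map $\cP^1\to\cP^n$ of degree $d$ whose $(n+1)(d-n)$ flattening
points are all real is projectively real.
\end{theorem}

Whether this {\em total reality property} persists in positive genus
was asked in \cite{ESS,DEISS}. For meromorphic functions with simple
critical points and distinct critical values it was established in
these two papers for $d\le4$, and by A.~Degtyarev \cite{De} for
$g>\frac14d^2+O(d)$. B.~Shapiro \cite{Sh} has recently lowered the
latter bound to $\frac19d^2+O(d)$ under an assumption on the
singularities of an auxiliary curve.

In positive genus there is also a phenomenon which has no counterpart
on $\cP^1$: it may be impossible for many flattening points to be real.
The classical example is due to F.~Klein.

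\begin{theorem}[\cite{Kl}]
At most $d(d-2)$ of the $3d(d-2)$ inflection points of a nonsingular
real plane curve of degree $d$ are real.
\end{theorem}

Klein's bound does not distinguish between the ovals. E.~Brugall\'e and
L.~L\'opez de Medrano \cite{BL} asked how the real inflection points
can be distributed among them. They gave the answer for quartics, and
constructed curves with about $d^2/4$ ovals, one of which carries
$d(d-2)$ inflection points. Hyperbolic plane curves were treated in
\cite{ABL}, rational curves in \cite{KS}, and linear series on
hyperelliptic curves in \cite{BCG}. These two lines of work lead to the
following question.

\medskip
\noindent{\bf Main Problem.} Let $\Psi$ be a map of degree $d$ from a
real curve to $\cP^n$.

\noindent i) How many of its flattening points can lie on a given
collection of ovals?

\noindent ii) Is $\Psi$ projectively real when this number is as large
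as possible?

\medskip
Our main result says that every oval left out of the collection costs
$n(n+1)$ flattening points. The map is not assumed to be real or
generic.

\begin{theorem}\label{th:main}
Let $A$ be a nonempty union of ovals of a real curve $(\C,\si)$, and
let $s$ be the number of the remaining ovals. Then every map
$\Psi:\C\to\cP^n$ satisfies
\begin{equation}\label{eq:main}
w(A)\le w(\C)-s\,n(n+1).
\end{equation}
\end{theorem}

\begin{theorem}\label{th:eq}
If equality holds in \eqref{eq:main}, then $\Psi$ is projectively real
in each of the following cases:

\noindent{\em a)} a hyperplane section $D$ of $\Psi$ is linearly
equivalent to $\si(D)$;

\noindent{\em b)} $s=g$;

\noindent{\em c)} $s=0$.
\end{theorem}

For $s=0$ the inequality is trivial, and case c) is the total reality
property asked for in the Main Problem and in Problem~4.1 of
\cite{DEISS}. Our chief interest is in $s>0$. At the extreme value
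$s=g$ the genus cancels from \eqref{eq:main}, so that each oval of an
$M$-curve behaves by itself like the real line in
Theorem~\ref{th:MTV}.

\begin{theorem}\label{th:M}
A map of degree $d$ from an $M$-curve to $\cP^n$ has at most
$$(n+1)(d-n)$$
flattening points on each oval. If one oval carries that many, then the
map is projectively real. For all $g$, $n$, and $d\ge n+g$ the bound is
attained, with distinct points, on some $M$-curve of genus $g$.
\end{theorem}

For example, a function of degree $d$ with $2d-2$ critical points on
one oval of an $M$-curve is projectively real, with no assumption on
its other $2g$ critical points. An oval of an $M$-curve of genus
$g\ge2$ carries at most $g(g-1)$ of the $g^3-g$ Weierstrass points. For
plane $M$-curves we get a bound which is linear in the degree, in
contrast with the examples of \cite{BL}.

\begin{corollary}\label{cor:plane}
Each oval of a nonsingular real plane curve of degree $d\ge2$ with
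$g+1-a$ ovals has at most $3(d-2)+6a$ inflection points. For $a=0$ this
is sharp in every degree.
\end{corollary}

Theorem~\ref{th:main} also limits the degrees in which all flattening
points can be real. The resulting inequality has the form of Clifford's
theorem, although the linear series need not be special.

\begin{corollary}\label{cor:clifford}
Let $\Psi$ be a map of degree $d$ from a real curve of genus $g\ge1$ to
$\cP^n$.

\noindent{\em i)} If all flattening points are real, then every oval
carries at least $n(n+1)$ of them.

\noindent{\em ii)} If the curve is an $M$-curve, then at least
$g(n+1)(2n-d)$ flattening points are not real. In particular, they can
all be real only if $d\ge2n$.

\noindent The bounds $n(n+1)$ and $d\ge2n$ are attained for all $g$ and
$n$.
\end{corollary}

The proofs use matrices of meromorphic differentials of rank one with
poles at the flattening points in $A$. Such a matrix yields a
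subharmonic function. The idea of using a positivity of this kind was
suggested by G.~Faltings' Hodge-theoretic proof of transversality for
projective structures with real monodromy \cite{Fa}; see P.~Dimakis and
R.~Wentworth \cite{DW} for the extension of his theorem to higher rank.
The term $s\,n(n+1)$ arises from cutting the curve along the remaining
ovals and applying Hopf's boundary point lemma.

\medskip
The paper is organized in the following way. In \S\ref{sc:proofs} we
deduce all the above statements from a vanishing result,
Proposition~\ref{prop:vanish}. This result is proved in
\S\ref{sc:rank}, and \S\ref{sc:rmk} lists some comments and questions
left open.

\section{Proofs}\label{sc:proofs}

We fix $(\C,\si)$, $\Psi$, and $A$ as in Theorem~\ref{th:main}. Put
$N=n+1$, and let $V\subset H^0(L)$ be the span of $e_0,\dots,e_n$. Let
$\Gamma_1,\dots,\Gamma_s$ be the ovals not contained in $A$, let $S$ be
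their union, and let $Z$ be the finite set of flattening points lying
in $A$.

We regard a basis of $V$ as a column $e$. We shall consider rows
$\nu=(\nu_0,\dots,\nu_n)$ of meromorphic sections of $K\otimes L^{-1}$
and the $N\times N$ matrices of meromorphic differentials
$$
\alpha=e\nu,\qquad \alpha_{ij}=e_i\nu_j.
$$
A change of basis is understood to act by
\begin{equation}\label{eq:basis}
e\mapsto Pe,\qquad \nu\mapsto\nu\bar P^{-1},\qquad
\alpha\mapsto P\alpha\bar P^{-1}.
\end{equation}
Here and below the bar is entrywise conjugation, without transposition.
With this rule the sum $\sum_j\nu_j\,h(e_j)$ is independent of the
basis for every {\em antilinear} map $h$ defined on $V$.

For each $x\in Z$ we fix a basis of $V$ whose elements vanish at $x$ to
orders $a_0<\dots<a_n$, and call it {\em adapted} to $x$. The
multiplicity of $x$ as a flattening point equals $\sum_j(a_j-j)$. We
call a row $\nu$ {\em admissible} if it is holomorphic outside $Z$ and
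at each $x\in Z$, in the basis adapted to $x$, one has
\begin{equation}\label{eq:adm}
\ord_x\nu_j\ge-a_j\quad\text{and}\quad\Res_x(e_i\nu_j)=0
\quad\text{for all $i,j$}.
\end{equation}
Denote by $\cN$ the complex vector space of admissible rows.

Conditions \eqref{eq:adm} involve only the polar part of $\nu$ at $x$.
Let $\Pi$ be the space of all collections $\pi$ of polar parts at the
points of $Z$ which satisfy them. Let $\cH$ be the space of antilinear
maps $h:V\to H^0(L)$ such that
\begin{equation}\label{eq:pair}
\sum_{x\in Z}\Res_x\sum_j\pi_j\,h(e_j)=0\quad\text{for all
$\pi\in\Pi$}.
\end{equation}

\begin{lemma}\label{lm:dim}
One has $\dim\cN=w(A)-N(d-g+1)+\dim\cH$. The space $\cH$ contains all
antilinear maps $V\to V$, so that $\dim\cH\ge N^2$.
\end{lemma}

\begin{proof}
At $x\in Z$ the polar part of $\nu_j$ has $a_j$ coefficients. The
residue conditions with $i\ge j$ are vacuous. Those with $i<j$ are
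independent, since $e_0,\dots,e_{j-1}$ have distinct orders smaller
than $a_j$. This leaves $a_j-j$ parameters, whence $\dim\Pi=w(A)$.

By Serre duality, $\pi\in\Pi$ comes from a global row exactly when the
sum in \eqref{eq:pair} vanishes for all antilinear $h:V\to H^0(L)$.
These are $Nh^0(L)-\dim\cH$ independent conditions on $\pi$. The row is
determined by $\pi$ up to a holomorphic one. Therefore
$$
\dim\cN=w(A)-Nh^0(L)+\dim\cH+Nh^0(K\otimes L^{-1}),
$$
and the Riemann--Roch theorem gives the formula. The last assertion
follows from the residue conditions in \eqref{eq:adm}.
\end{proof}

We write $\si^*$ for the ordinary pull-back of complex-valued forms and
cohomology classes; it is $\CC$-linear. Let $H^-\subset H^1(\C;\CC)$ be
its $(-1)$-eigenspace, and let $H_S$ be the span of the classes
Poincar\'e dual to $\Gamma_1,\dots,\Gamma_s$.

\begin{lemma}\label{lm:top}
The set $\C\setminus S$ is connected, $H_S\subset H^-$, and
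$\dim H^-/H_S=g-s$.
\end{lemma}

\begin{proof}
The quotient $(\C\setminus S)/\si$ is obtained from the connected
surface $\C/\si$ by removing part of its boundary, so it is connected.
Each component of $\C\setminus S$ maps onto it. Since a point of $A$ is
the only preimage of its image, there is just one component.

Consequently, for each $k$ some closed path crosses $\Gamma_k$ once and
misses the rest of $S$, and so $\dim H_S=s$. As $\si$ fixes $\Gamma_k$
pointwise and reverses the orientation of $\C$, we have
$H_S\subset H^-$. Finally, $\si^*$ interchanges $H^{1,0}$ and
$H^{0,1}$, whence $\dim H^-=g$.
\end{proof}

Choose a point $p_k\in\Gamma_k$ for each $k$. If $\nu$ is admissible,
then the entries of $\alpha=e\nu$ have no residues. Hence the entries
of
$$
\eta=\alpha-\si^*\alpha
$$
define cohomology classes on $\C$, and these lie in $H^-$. Taking the
classes modulo $H_S$, together with the values
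$\nu(p_1),\dots,\nu(p_s)$, we obtain a linear map
$$
\Lambda:\cN\to(H^-/H_S)^{N^2}\oplus\CC^{sN}.
$$
The following statement is proved in \S\ref{sc:rank}.

\begin{proposition}\label{prop:vanish}
The map $\Lambda$ is injective.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemmas~\ref{lm:dim} and~\ref{lm:top} and
Proposition~\ref{prop:vanish},
$$
w(A)-N(d-g+1)+\dim\cH\le(g-s)N^2+sN.
$$
Formula \eqref{eq:total} can be written as $w(\C)=N(d-g+1)+(g-1)N^2$.
Hence
\begin{equation}\label{eq:refined}
w(A)\le w(\C)-sN(N-1)-(\dim\cH-N^2),
\end{equation}
and $\dim\cH\ge N^2$ gives \eqref{eq:main}.
\end{proof}

To study the case of equality, introduce the holomorphic line bundle
$L^\si$ whose fibre over $z$ is the complex conjugate of
$L_{\si(z)}$. A section $f$ of $L$ gives a section
$f^\si(z)=\overline{f(\si z)}$ of $L^\si$. The map $f\mapsto f^\si$ is
antilinear, and it acts on divisors by $\si$. In particular, it
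preserves the order of vanishing at every real point. Thus, for $x\in Z$
and any row satisfying \eqref{eq:adm} at $x$,
\begin{equation}\label{eq:regular}
\sum_j\nu_j\,e_j^\si\quad\text{is holomorphic at $x$}.
\end{equation}

\begin{lemma}\label{lm:real}
If $\si$ preserves the set of divisors of nonzero elements of $V$, then
$\Psi$ is projectively real.
\end{lemma}

\begin{proof}
The assumption gives an isomorphism $L^\si\cong L$, that is, a lift of
$\si$ to $L$ which is antilinear on the fibres, and the induced
antilinear map $J$ on sections preserves $V$. The square of the lift is
a holomorphic automorphism of $L$, hence a constant. The constant is
positive, because over a real point the lift is an antilinear map of a
line to itself. After rescaling, $J^2=1$, so $V$ has a basis fixed by
$J$. This basis provides the required coordinates.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:eq}]
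By \eqref{eq:refined} and its derivation, equality in \eqref{eq:main}
implies that every element of $\cH$ takes values in $V$ and that
$\Lambda$ is an isomorphism.

\smallskip
\noindent Case a). Here $L^\si\cong L$, so $h(f)=f^\si$ is an
antilinear map $V\to H^0(L)$. By \eqref{eq:regular} it belongs to
$\cH$. Therefore it preserves $V$, and Lemma~\ref{lm:real} applies.

\smallskip
\noindent Case b). Now $H^-=H_S$. Since $\Lambda$ is onto, an
admissible row can take arbitrary values at $p_1,\dots,p_g$. By
\eqref{eq:regular}, $\sum_j\nu_je_j^\si$ is a holomorphic section of
$K\otimes L^{-1}\otimes L^\si$. Its values at $p_1,\dots,p_g$ are also
arbitrary, because the $e_j^\si$ have no common zero. Thus
$h^0(K\otimes L^{-1}\otimes L^\si)\ge g$. By the Riemann--Roch theorem
the degree zero bundle $L\otimes(L^\si)^{-1}$ has a nonzero section.
So it is trivial, and we are in case~a).

\smallskip
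\noindent Case c). All zeros of $W$ are real. Hence $\rho=W^\si/W$ is a
holomorphic section without zeros of $F^N$, where $F=\Hom(L,L^\si)$.
The vectors $\phi\in F$ with $\phi^N=\rho$ form an unramified covering
of $\C$, and $\si$ lifts to it by $\phi\mapsto\bar\phi^{-1}$. Near a
real point, in a frame of $L$ and the conjugate frame of $L^\si$, we
have $\rho(z)=\overline{W(\bar z)}/W(z)$. So $|\phi|=1$ over real
points, and all their preimages are real.

Let $\C'$ be a component of the covering. It contains real points and
is therefore invariant. The flattening points of the composite map
$\C'\to\cP^n$ are the preimages of those of $\Psi$, so they are all
real. The pull-backs of $L$ and $L^\si$ are isomorphic by means of
$\phi$. By case~a), the set of hyperplane sections on $\C'$ is
invariant. The same then holds on $\C$, and Lemma~\ref{lm:real}
applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:M}]
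If $A$ is one oval of an $M$-curve, then $s=g$ and the right-hand side
of \eqref{eq:main} equals $N(d-n)$. This and Theorem~\ref{th:eq}\,b)
give the first two assertions.

For the third, put $m=d-n\ge g$; we may assume $m\ge1$. Choose distinct
real numbers $x_1,\dots,x_m$, put $z_j=x_j+i\eps$ with $\eps>0$, and
let $V_\eps$ be the space of polynomials $f$ of degree at most $d$ such
that
\begin{equation}\label{eq:glue}
f(z_j)+f(\bar z_j)=0,\qquad j=1,\dots,m.
\end{equation}
This space is invariant under conjugation. For real $t$ it contains a
nonzero polynomial divisible by $(z-t)^N$ exactly when
$$
D_\eps(t)=\det\Bigl(\re\bigl((z_j-t)^Nz_j^{k-1}\bigr)\Bigr)_{1\le
j,k\le m}
$$
vanishes. For each $l$ we have, locally uniformly in $\tau$,
$$
\lim_{\eps\to0}\eps^{-N}D_\eps(x_l+\eps\tau)=
\re\bigl((i-\tau)^N\bigr)\,\det\bigl(x_j^{k-1}\bigr)
\prod_{j\ne l}(x_j-x_l)^N.
$$
The limit has $N$ simple real zeros. So for small $\eps$ the
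polynomial $D_\eps$ is nonzero and has $Nm$ distinct real zeros. In
particular, conditions \eqref{eq:glue} are independent and
$\dim V_\eps=N$. The Wronskian of $V_\eps$ has $Nm$ zeros on $\cP^1$ in
all. Hence they are all real and simple, and $V_\eps$ has no base
points. Fix such an $\eps$.

Identify $z_j$ with $\bar z_j$ for $j\le g$. We get a real nodal curve
$\C_0$ of arithmetic genus $g$. The first $g$ conditions
\eqref{eq:glue} define a line bundle $L_0$ of degree $d$ on it, with
$h^0(L_0)=d+1-g$ and hence $h^1(L_0)=0$. Write $L_0=\cO(D)$, where $D$
is the divisor of a real element of $V_\eps$ not vanishing at the
nodes. Now smooth the nodes by the gluings
$(z-z_j)(z'-\bar z_j)=\delta$, leaving the rest of the curve, together
with $D$, unchanged. For small $\delta>0$ each node turns into an oval
$|z-z_j|^2=\delta$, so the resulting curve $\C_\delta$ is an $M$-curve
of genus $g$.

Since $h^1(L_0)=0$, a real basis of $V_\eps$ extends to real sections
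of $\cO(D)$ on $\C_\delta$ depending analytically on $\delta$. For
small $\delta$ they are independent and have no common zero. The $Nm$
simple real zeros of their Wronskian persist on the oval coming from
the real line.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:plane}]
Apply \eqref{eq:main} to one oval, with $n=2$ and $s=g-a$.

For sharpness let $d\ge3$ and take Harnack's $M$-curve of degree $d$;
see \cite{Mi}. There are three lines $l_1,l_2,l_3$ and three disjoint
arcs $c_1,c_2,c_3$ on one of its ovals with the following property.
For $j\ne i$ the arc $c_i$ misses $l_j$, and it crosses the affine line
$l_i\setminus l_j$ at $d$ points, in their order on that line. Work in
the affine plane complementary to $l_j$. Between consecutive crossings
we get $d-1$ pieces of $c_i$ lying alternately on the two sides of
$l_i$. Near a point of a piece farthest from $l_i$ the curve bends
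towards $l_i$. Since the crossings are ordered, at all these farthest
points the curve runs in the same direction. So its curvature changes
sign at least $d-2$ times on $c_i$, and the oval has at least $3(d-2)$
inflection points.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:clifford}]
i) If the curve has other ovals besides a given oval $\Gamma$, let $A$
be their union. Then $s=1$ and $w(\Gamma)=w(\C)-w(A)\ge n(n+1)$. If
$\Gamma$ is the only oval, then $w(\Gamma)=w(\C)\ge gn(n+1)$ by
\eqref{eq:total}, since $d\ge n$.

ii) By Theorem~\ref{th:M}, the number of nonreal flattening points is
at least
$$
N\bigl(d+n(g-1)\bigr)-(g+1)N(d-n)=gN(2n-d).
$$

Finally, consider the $M$-curve $y^2=(x-b_1)\cdots(x-b_{2g+2})$ with
distinct real $b_i$, and the map $(1:x:\dots:x^n)$ of degree $2n$. Its
flattening points are the $2g+2$ ramification points of $x$, each of
multiplicity $n(n+1)/2$, and every oval contains two of them.
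\end{proof}

\section{Differentials of rank one}\label{sc:rank}

This section is devoted to Proposition~\ref{prop:vanish}. We keep the
notation of \S\ref{sc:proofs}.

\subsection{Subharmonic functions}\label{par:sub}

Besides the strong maximum principle we use two standard facts. First,
a continuous function on a disc which is subharmonic away from the
centre is subharmonic in the whole disc. (Add $\eps\log|z|$ and let
$\eps\to0$.) The second is Hopf's lemma \cite[Lemma~3.4]{GT}: if $u$
is smooth up to the boundary and subharmonic near a smooth boundary
point $p$ of a domain, and $u<u(p)$ inside the domain, then the normal
derivative of $u$ at $p$ is nonzero.

Our subharmonic functions come from the following observation. Note
that $\tr(X\bar X)=\sum_{i,j}X_{ij}\overline{X_{ji}}$ is real for every
square matrix $X$, but in general can have either sign.

\begin{lemma}\label{lm:rank}
If $X=ab$ is the product of a column and a row, then
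$\tr(X\bar X)=|b\bar a|^2$. If $Y(z)$ is a matrix of complex harmonic
functions, then
\begin{equation}\label{eq:laplace}
\partial_z\partial_{\bar z}\tr(Y\bar Y)=
\tr\bigl(Y_z\overline{Y_z}\bigr)+
\tr\bigl(Y_{\bar z}\overline{Y_{\bar z}}\bigr).
\end{equation}
In particular, $\tr(Y\bar Y)$ is subharmonic if $Y_z$ and $Y_{\bar z}$
have rank at most one everywhere.
\end{lemma}

\begin{proof}
We have $\tr(ab\bar a\bar b)=(b\bar a)(\bar ba)$, and the two factors
are conjugate. Formula \eqref{eq:laplace} follows from the Leibniz
rule, as $Y_{z\bar z}=0$, $(\bar Y)_{\bar z}=\overline{Y_z}$, and
$(\bar Y)_z=\overline{Y_{\bar z}}$.
\end{proof}

\subsection{A primitive on the cut surface}\label{par:cut}

Let $\nu\in\cN$ satisfy $\Lambda(\nu)=0$. The classes of the entries of
$\eta=\alpha-\si^*\alpha$ lie in $H_S$, so $\eta$ has zero integral
over every closed path which avoids $S\cup Z$. Hence $\eta=dY$ for a
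single-valued matrix $Y$ of harmonic functions on
$\C\setminus(S\cup Z)$. This set is connected by Lemma~\ref{lm:top},
and $\si^*\eta=-\eta$. Therefore $Y+Y\circ\si$ is constant, and after
adding a constant to $Y$ we have
\begin{equation}\label{eq:odd}
Y\circ\si=-Y.
\end{equation}
This normalization determines $Y$. Put
$$
u=\tr(Y\bar Y).
$$
The change of basis \eqref{eq:basis} replaces $Y$ by $PY\bar P^{-1}$
and $Y\bar Y$ by $PY\bar YP^{-1}$. Thus $u$ does not depend on the
basis of $V$.

Let $\Sigma$ be the compact connected surface obtained by cutting $\C$
along $S$. Its interior is $\C\setminus S$, and its boundary consists
of two copies of each $\Gamma_k$.

\begin{lemma}\label{lm:boundary}
The function $u$ extends smoothly to the boundary of $\Sigma$. It is
constant on each boundary circle, and each boundary circle contains a
point at which $du=0$.
\end{lemma}

\begin{proof}
The form $\eta$ is smooth in a neighbourhood of $S$, so $Y$ extends
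smoothly to the boundary. Since $\si$ is the identity on $\Gamma_k$,
the restriction of $\eta$ to $\Gamma_k$ is zero. So $Y$ is constant on
each copy of $\Gamma_k$. Finally, $\nu(p_k)=0$ and $\si(p_k)=p_k$.
Hence both $\alpha$ and $\si^*\alpha$ vanish on the whole tangent plane
at $p_k$, and $dY=0$ at both copies of $p_k$.
\end{proof}

\subsection{The maximum principle}\label{par:max}

The matrix $Y$ may be unbounded near $Z$. The admissibility conditions
are chosen so that $u$ is not.

\begin{lemma}\label{lm:poles}
The function $u$ extends continuously to $Z$, and the extension is
subharmonic in the interior of $\Sigma$.
\end{lemma}

\begin{proof}
Outside $Z$ we have $\partial Y=\alpha$ and
$\bar\partial Y=-\si^*\alpha$. Both matrices have rank at most one, so
$u$ is subharmonic there by Lemma~\ref{lm:rank}.

Let $x\in Z$. Use the basis adapted to $x$ and a local coordinate $z$
centred at $x$ in which $\si(z)=\bar z$. As $\alpha$ has no residue, it
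has a meromorphic primitive $M(z)$ near $x$. Then
$$
Y(z)=M(z)-M(\bar z),
$$
because both sides have differential $\eta$ and satisfy
\eqref{eq:odd}. By \eqref{eq:adm}, $\ord_x\alpha_{ij}\ge a_i-a_j$. So
each nonconstant term $z^k$ in the Laurent series of $M_{ij}$ has
$k-1\ge a_i-a_j$. For every integer $k$,
$$
|z^k-\bar z^k|\le2|k|\,|\im z|\,|z|^{k-1}.
$$
Summing over the series, we find that in a smaller disc
$$
|Y_{ij}(z)|\le c\,|\im z|\,|z|^{a_i-a_j}
$$
with some constant $c$. In each product $Y_{ij}\overline{Y_{ji}}$ the
powers of $|z|$ cancel, and so $|u(z)|\le N^2c^2|\im z|^2$. Thus $u$
extends continuously by $u(x)=0$. The extension is subharmonic by
\S\ref{par:sub}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vanish}]
Let $\Lambda(\nu)=0$, and let $u$ be the function constructed above. It
is continuous on $\Sigma$ and subharmonic in the interior. Suppose that
it is not constant. Then it attains its maximum only on the boundary.
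By Lemma~\ref{lm:boundary} it attains it along a whole boundary circle,
and hence at a point where $du=0$. This contradicts Hopf's lemma.

So $u$ is constant, and both nonnegative terms in \eqref{eq:laplace}
vanish. In a coordinate disc disjoint from $S\cup Z$, with $L$
trivialized, we have $Y_z=e\nu$, and Lemma~\ref{lm:rank} gives
$$
\sum_j\nu_j(z)\,\overline{e_j(z)}=0.
$$
Differentiating with respect to $\bar z$, we get
$\sum_j\nu_j(z)\,\overline{e_j^{(i)}(z)}=0$ for $i=0,\dots,n$. The
determinant of this linear system is $\overline{W(z)}$, which has only
isolated zeros. Hence $\nu=0$.
\end{proof}

\section{Remarks and problems}\label{sc:rmk}

\noindent I. For a {\em real} map the bound of Theorem~\ref{th:M} is
the one predicted by the Grassmann convexity conjecture of B.~and
M.~Shapiro, see \cite{SSS}. Indeed, fix an oval $\Gamma$ of an
$M$-curve, and add to $L$ one point on each other oval on which $L$ has
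odd degree. Every real section of the new bundle has a zero on each of
the other $g$ ovals. So these sections form a Chebyshev system on
$\Gamma$, of dimension at most $d+1$, which contains $V$. The
conjecture would then allow the Wronskian of $V$ at most $(n+1)(d-n)$
zeros on $\Gamma$. For two-dimensional subspaces it is proved in
\cite{SSS}, so for real functions on $M$-curves the bound can also be
derived from that paper.

\medskip
\noindent II. Theorem~\ref{th:M} applies to any linear system on a
plane $M$-curve of degree $d\ge3$. For instance, the system of conics
shows that each oval has at most $6(2d-5)$ sextactic points. In another
direction, \eqref{eq:main} shows that if one oval of a nonsingular
plane curve carries $d(d-2)$ inflection points, then there are at most
$d(d-2)/3$ other ovals. The curves constructed in \cite{BL} have about
$d^2/4$.

\begin{problem}
What is the largest number of ovals of a nonsingular real plane curve
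of degree $d$ with $d(d-2)$ inflection points on one oval?
\end{problem}

\medskip
\noindent III. Our proof of the inequality $d\ge2n$ needs $g+1$ ovals,
and it does not describe the case $d=2n$, which includes the canonical
map.

\begin{problem}
Suppose that a map of degree $d$ from an arbitrary real curve of
positive genus to $\cP^n$ has only real flattening points. Is
$d\ge2n$, with equality only for double coverings of the rational
normal curve? In particular, is every real curve of genus $g\ge2$ with
only real Weierstrass points hyperelliptic?
\end{problem}

\medskip
\noindent IV. For $0<s<g$ we have proved the reality of extremal maps
only under assumption~a) of Theorem~\ref{th:eq}.

\begin{problem}
Does equality in \eqref{eq:main} always imply that $\Psi$ is
projectively real?
\end{problem}

\end{document}
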